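# Diagonalization in nearly optimal bit complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that diagonalizes any $n\times n$ complex matrix to backward error $\delta$ at the cost of $O((\log\log(n/\delta))^3)$ matrix multiplications, using $O(\log(n/\delta))$ bits of precision. It also computes a Schur form. Earlier bounds for general matrices were $O(\log^2(n/\delta))$ fast multiplications with $O(\log^4(n/\delta)\log n)$ bits, and $O(n^3\log^2(n/\delta))$ operations with $O(\log(n/\delta))$ bits. Our bit complexity is quasi-linear in $\log(1/\delta)$. It matches that of integer matrix multiplication up to a power of $\log\log(n/\delta)$.

## 1. Introduction

We count operations as in Banks, Garza-Vargas, Kulkarni and Srivastava [4]. An arithmetic operation, square root or comparison on $p$-bit floating-point numbers costs one unit. So does drawing a Gaussian or uniform variable to $p$ bits. Norms are spectral norms, $\kappa(V)=\|V\|\|V^{-1}\|$, and logarithms are to base 2.

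Fix an algorithm that multiplies $m\times m$ matrices $X,Y$ in at most $T(m)$ operations, with error at most $m^{O(1)}2^{-p}\|X\|\|Y\|$. Assume that $T(m)/m^2$ is nondecreasing and $T(2m)=O(T(m))$. One may take $T(m)=O(m^3)$, or $T(m)=O(m^{\omega+\eta})$ for any $\eta>0$, where $\omega$ is the exponent of matrix multiplication [11].

**Theorem 1.** There is a randomized algorithm with the following guarantee. Given $A\in\mathbb C^{n\times n}$ with $n\ge2$ and $\|A\|\le1$, and given $0<\delta\le1/2$, it performs
$$O\big(T(n)\,(\log\log(n/\delta))^3\big)\quad\text{operations with}\quad O(\log(n/\delta))\quad\text{bits of precision.}$$
With probability at least $1-1/n$ it returns an invertible $V$ and a diagonal $\Lambda$ such that
$$\|A-V\Lambda V^{-1}\|\le\delta,\qquad \kappa(V)\le 32n^{2.5}/\delta,$$
together with $Q$ and an upper triangular $R$ such that $\|A-QRQ^*\|\le\delta$ and $\|Q^*Q-I\|\le\delta$. Its bit complexity is
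$$O\big(T(n)\log(n/\delta)\,(\log\log(n/\delta))^4\big).$$

### Previous results

Write $\ell=\log(n/\delta)$. Constant factors are omitted in the table.

| Source | Problem | Operations | Bits of precision |
|---|---|---|---|
| Banks, Garza-Vargas, Kulkarni, Srivastava [4] | general diagonalization | $T(n)\ell^2$ | $\ell^4\log n$ |
| Banks, Garza-Vargas, Srivastava [5] | general, by shifted QR | $n^3\ell^2\log^2\ell$, plus some at higher precision | $\ell^2\log\ell$ |
| Shah [18] | Hermitian only | $T(n)\,\mathrm{poly}(\ell)$ | $\ell$ |
| Colbrook [8] | general Schur form | $n^3\ell^2$ | $\ell$ |
| **Theorem 1** | general diagonalization and Schur form | $T(n)\log^3\ell$ | $\ell$ |

Colbrook's theorem solved Problem 3.3 of [1], which asked for logarithmic precision in nearly cubic time. Theorem 1 goes beyond these results in two ways.

* It attains logarithmic precision for general matrices in nearly matrix multiplication time.
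* It reduces the overhead over matrix multiplication from $\ell^2$ to $\log^3\ell$. This is an improvement even when $T(n)=O(n^3)$.

Up to powers of $\log\ell$, the bit complexity falls from $T(n)\ell^6\log n$ in [4] and $n^3\ell^3$ in [8] to $T(n)\ell$. This answers Question 3 of [4, §6]. Section 7 shows that multiplication of integer matrices with $\Theta(\ell)$-bit entries reduces to diagonalization, so a substantial further improvement would also speed up that problem.

Our constants are large, and we do not match Shah's optimal leading constant in the precision for Hermitian matrices. Deterministic algorithms in exact arithmetic are given in [9, 19].

### Method

We use the Gaussian regularization of [4], followed by spectral bisection [6] with Newton's sign iteration [17], splitting along circles as in [2]. Two factors of $\ell$ have to be removed.

The first comes from finding a balanced split. Most eigenvalues may lie in a tiny cluster, with outliers at every scale around it, and binary search locates the cluster one bit at a time. Neff and Reif [15] and Pan [16] overcame the analogous obstacle for polynomials. Applying their algorithms to the characteristic polynomial, however, requires about $n\ell$ bits.

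Our main new step is Lemma 9. A cluster of relative radius $2^{-L}$ forces a random block Krylov matrix to be nearly singular. Every approximate null vector then yields a scalar polynomial of degree $O(\ell/L)$ with a root within $2^{-\Omega(L)}$ of the cluster. That root can be found using $O(\ell)$ bits.

The second factor comes from eigenvalues near the splitting circle. We choose a circle near which there are few eigenvalues, perform $O(\log\ell)$ Newton steps, and finish on a much smaller matrix (Lemma 5).

## 2. Conventions and quoted results

Let $\kappa_V(B)$ be the least condition number of an eigenvector matrix of $B$, and let $\operatorname{gap}(B)$ be the least distance between two of its eigenvalues. A *Gaussian matrix* has independent standard complex Gaussian entries.

**Fact A** ([4, Theorem 3.6]). Let $A$ be $n\times n$ with $\|A\|\le1$, let $0<\gamma<1/2$, and let $\sqrt n\,G$ be a Gaussian matrix. For all $t,r>0$, the bounds $\kappa_V(A+\gamma G)<t$, $\operatorname{gap}(A+\gamma G)>r$ and $\|G\|<4$ all hold, except with probability at most
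$$\frac{576}{r^2}\Big(\frac{trn}{\gamma}\Big)^8+\frac{9n^3}{\gamma^2t^2}+2e^{-2n}.$$

**Fact B** (Pan [16]). Let $f$ be a complex polynomial of degree $e\ge2$, with leading coefficient $f_e$ and all roots in the unit disc. Let $\beta\ge e\log e$. One can compute $z_1,\dots,z_e$ with
$$\Big\|f-f_e\prod_j(z-z_j)\Big\|_1\le2^{-\beta}\|f\|_1$$
in $O(e\log^2e\,(\log^2e+\log\beta))$ operations with $O(\beta)$ bits of precision. Here $\|\cdot\|_1$ is the sum of the moduli of the coefficients.

**Parameters.** Let $b$ be the least power of two with $b\ge C_0\log(n/\delta)$, where $C_0$ is a large absolute constant, and put
$$K=2^b.$$
We may assume $b\ge4096$ and $K\ge(nb)^{10}$. All matrices below have dimensions $O(n)$.

**Accuracy.** A quantity is *moderate* if it is at most $K^{O(1)}$. We compute something *accurately* if, for any prescribed constant $a$, we can compute it to absolute error $K^{-a}$ with $O(b)$ bits, from inputs known to error $K^{-a'}$ for a suitable constant $a'$. Implied constants may depend on $a$.

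A bounded number of sums and products of matrices of moderate norm can be computed accurately. Longer computations are analysed explicitly.

**Probability.** Every random step uses fresh randomness. Apart from the initial perturbation of $A$, each fails with probability $O(1/K)$, conditionally on the past. The lemmas describe what happens when no step fails, and we take a union bound in Section 6.

For a Gaussian matrix $\Omega$ with at most $n$ rows and columns, we use
$$\|\Omega\|_F\le K,\qquad\text{and}\qquad \|\Omega^{-1}\|\le K\ \text{ if $\Omega$ is square.}\tag{1}$$
Each bound fails with probability at most $n^2/K^2$. The first is Markov's inequality. For the second, $\|\Omega^{-1}\|_F^2=\sum_i d_i^{-2}$, where $d_i$ is the distance from column $i$ to the span of the others, and $d_i^2$ is exponential with mean 1.

## 3. Inversion and Newton's iteration with $O(b)$ bits

The analysis of fast inversion in [10] loses a power of the condition number at each level of recursion. One correction step per level removes this loss. Combining recursive inversion with Newton correction goes back to Bailey and Ferguson [3].

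**Lemma 2.** Let $H$ be positive definite of order $m$, with $\|H\|$ and $\|H^{-1}\|$ moderate. For any constant $a$, we can compute an upper triangular $Z$ with $\|Z^*HZ-I\|\le K^{-a}$ in $O(T(m))$ operations with $O(b)$ bits. Consequently, if $\|Y\|$ and $\|Y^{-1}\|$ are moderate, then $Y^{-1}$ can be computed accurately in $O(T(m))$ operations.

*Proof.* Let the spectrum of $H$ lie in $[1/\Gamma,\Gamma]$, with $\Gamma\ge K$ moderate. Put $\varepsilon=K^{-a}$, increasing $a$ if necessary. We show by induction that every call in the following recursion has residual at most $\varepsilon$, while its input has spectrum in $[1/(2\Gamma),2\Gamma]$. These two properties imply
$$\|Z\|^2\le4\Gamma,\qquad \|ZZ^*-H^{-1}\|\le2\Gamma\varepsilon.\tag{2}$$

For $m=1$, take an inverse square root. Otherwise split $H$ into nearly equal blocks, and compute $Z_1$ recursively for $H_{11}$. Form $F=Z_1Z_1^*H_{12}$ and $S=H_{22}-H_{12}^*F$, storing $S$ as a Hermitian matrix. Compute $Z_2$ recursively for $S$, and put
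$$Z_0=\begin{pmatrix}Z_1&-FZ_2\\0&Z_2\end{pmatrix},\qquad E=Z_0^*HZ_0-I.$$

By (2), $F$ and $S$ are within $\Gamma^{O(1)}\varepsilon$ of $H_{11}^{-1}H_{12}$ and of the exact Schur complement, respectively. Hence $\|E\|\le\Gamma^{O(1)}\varepsilon$.

Let $N$ be upper triangular with $N+N^*=E$ and real diagonal, and return $Z=Z_0(I-N)$. The first-order terms in $(I-N)^*(I+E)(I-N)-I$ cancel. The residual, including rounding, is therefore at most $\Gamma^{O(1)}(\varepsilon^2+2^{-p})$. The exponent here is independent of $a$, so the residual is at most $\varepsilon$ for large $a$ and suitable $p=O(b)$.

The spectra of $H_{11}$ and of the exact Schur complement lie in the convex hull of the spectrum of $H$. The spectral interval thus widens by only $\Gamma^{O(1)}\varepsilon$ at each of $O(\log m)$ levels, which closes the induction.

The cost of the levels decreases geometrically. Finally, $Y^{-1}=(Y^*Y)^{-1}Y^*$. ∎

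Let $g(x)=(x+x^{-1})/2$. The matrix $\operatorname{sgn}X=X(X^2)^{-1/2}$ acts as $\pm I$ on the spectral subspaces of the right and left half-planes. Colbrook [8] proves a stability bound like the next one by contour integration. We give a direct argument.

**Lemma 3.** Let $X_0$ have order $m$. Suppose that, for a moderate $\Gamma$,
$$\kappa_V(X_0)\le\Gamma,\qquad |\operatorname{Re}x|\ge(1+|x|^2)/\Gamma\quad\text{for every eigenvalue }x.\tag{3}$$
Then all iterates $X_{j+1}=g(X_j)$ satisfy (3). For $J=O(b)$, the iterate $X_J$ can be computed accurately in $O(J\,T(m))$ operations. The matrix $\operatorname{sgn}X_0$ can be computed accurately in $O(b\,T(m))$ operations.

*Proof.* Put $w(x)=\sqrt{1+|x|^2}$. The bounds $\big||x|-|x|^{-1}\big|\le2|g(x)|\le|x|+|x|^{-1}$ give
$$\frac{w(x)^2}{2|x|}\le w(g(x))\le\frac{w(x)^2}{\sqrt2\,|x|}.$$
Since $\operatorname{Re}g(x)=\operatorname{Re}x\cdot w(x)^2/(2|x|^2)$, the upper bound shows that (3) is preserved. In particular, every eigenvalue of every iterate has $|x|\ge1/\Gamma$ and $w(x)\le\Gamma$. The lower bound and $|xy-1|\le w(x)w(y)$ give
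$$\tfrac12\Big|1-\frac1{xy}\Big|\,w(x)w(y)\le2\,w(g(x))\,w(g(y)).\tag{4}$$

Write $X_j=V\Lambda_jV^{-1}$ with $\kappa(V)\le\Gamma$, and write the computed iterate as $V(\Lambda_j+E_j)V^{-1}$. With $x_i$ the diagonal entries of $\Lambda_j$, let
$$e_j=\max_{i,l}\frac{|(E_j)_{il}|}{w(x_i)w(x_l)}.$$
If $\|E_j\|\le1/(2\Gamma)$, then
$$g(\Lambda_j+E_j)-g(\Lambda_j)=\tfrac12\big(E_j-\Lambda_j^{-1}E_j\Lambda_j^{-1}\big)+O(\Gamma^3\|E_j\|^2).$$
In that case Lemma 2 also lets us perform the step with any prescribed error $\eta=K^{-O(1)}$. By (4),
$$e_{j+1}\le2e_j+\Gamma'(e_j^2+\eta),\qquad e_0\le\Gamma'\eta,$$
where $\Gamma'=(2m\Gamma)^{O(1)}$ is chosen at least $2m\Gamma^3$.

If $4^J\Gamma'^2\eta\le1$, induction gives $e_j\le4^j\Gamma'\eta$ and $\|E_j\|\le m\Gamma^2e_j\le1/(2\Gamma)$ for $j\le J$. Since $4^J$ is moderate, $X_J$ is computed accurately.

Finally, for $\operatorname{Re}x>0$, the map $g$ squares $y=(x-1)/(x+1)$, and (3) gives $1-|y|^2\ge2/\Gamma$. The left half-plane is symmetric. So $\log\Gamma+O(\log b)=O(b)$ steps give the sign accurately. ∎

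## 4. Counting eigenvalues and computing projectors

Call a matrix $B$ *tame* if
$$\|B\|\le3,\qquad\kappa_V(B)\le K,\qquad\operatorname{gap}(B)\ge1/K.$$
In Sections 4 and 5, $B$ is a stored tame matrix of order $m$, with $2\le m\le n$. Write $B=V\operatorname{diag}(\lambda_i)V^{-1}$ with $\|V\|=1$ and $\|V^{-1}\|\le K$.

Let $\Delta(c,r)$ be the closed disc with centre $c$ and radius $r$, and let $\#(c,r)$ be the number of eigenvalues in it. For every disc we use, $|c|$, $r$ and $1/r$ are moderate.

**The filter.** Draw $r'$ uniformly from a subinterval of $[r,2r]$ of length at least $r/(8b^2)$, and let $M=(B-c)/r'$. Except with probability $O(mb^2K^{-3})$, every eigenvalue $\mu$ of $M$ satisfies $\big||\mu|-1\big|\ge K^{-3}$. For $x=(1+\mu)/(1-\mu)$ we have
$$\frac{2\operatorname{Re}x}{1+|x|^2}=\frac{1-|\mu|^2}{1+|\mu|^2}.$$
Hence $X_0=(I+M)(I-M)^{-1}$ satisfies (3) with $\Gamma=K^4$. Its Newton iterates are
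$$X_J=(I+M^N)(I-M^N)^{-1},\qquad N=2^J.\tag{5}$$
For $N=b^{O(1)}$, Lemma 3 computes $X_J$ accurately in $O(T(m)\log b)$ operations. The power $M^N$ is never formed. For every $J$, the matrix $(I+\operatorname{sgn}X_J)/2$ is the spectral projector of $B$ for $\Delta(c,r')$.

**Lemma 4 (counting).** For $1/(4b^2)\le\theta\le1$, in $O(T(m)\log b)$ operations we can find an integer $\nu$ with
$$\#(c,r)\le\nu\le\#(c,(1+\theta)r).$$

*Proof.* Draw $r'$ from $[r,(1+\theta/2)r]$. Take $N=2^J=O(b^3)$ with $(1+\theta/3)^N\ge K^6$, and let $F=(I+X_J)/2=(I-M^N)^{-1}$.

The $i$th eigenvalue of $F$ has modulus at least $1/2$ if $\lambda_i\in\Delta(c,r)$. It has modulus at most $2K^{-6}$ if $\lambda_i\notin\Delta(c,(1+\theta)r)$. The ordered singular values $\sigma_j$ of $F$ are within a factor $K$ of the ordered moduli of its eigenvalues. So $\sigma_j\ge1/(2K)$ for $j\le\#(c,r)$, and $\sigma_j\le2K^{-5}$ for $j>\#(c,(1+\theta)r)$. It follows that
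$$\operatorname{tr}\big(F^*F(F^*F+K^{-6}I)^{-1}\big)=\sum_j\frac{\sigma_j^2}{\sigma_j^2+K^{-6}}$$
lies within $4mK^{-4}$ of the required interval. Compute this trace accurately and round it. ∎

**Lemma 5 (finishing the sign iteration).** Let $X$ have order $m$ and satisfy (3) with $\Gamma=K^4$. Let $b\le k\le m$, and let $\varepsilon=K^{-a}$ for a sufficiently large constant $a$. Suppose that all but at most $k$ eigenvalues of $X$ satisfy $|x^2-1|\le\varepsilon$. Then $\operatorname{sgn}X$ can be computed to error $K^{C}\varepsilon$, with $C$ independent of $a$, in $O(T(m)+b\,T(k))$ operations with $O(b)$ bits.

*Proof.* In this proof, exponents written as $K^{O(1)}$ are independent of $a$.

*Step 1: a low-rank factorization.* Write $E=X^2-I=E_0+E_1$, where $\operatorname{rank}E_0\le k$ and $\|E_1\|\le K^4\varepsilon$. Draw an $m\times k$ Gaussian matrix $\Omega$, and put
$$Y=E\Omega,\qquad H=Y^*Y+\varepsilon^2I,\qquad\Pi=YH^{-1}Y^*.$$
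The singular value decomposition of $Y$ shows that $0\preceq\Pi\preceq I$ and $\|(I-\Pi)Y\|\le\varepsilon$.

Choose an $m\times k$ isometry $Q$, independent of $\Omega$, with $E_0=E_0QQ^*$. Let $F=(Q^*\Omega)^{-1}Q^*$. By (1), $\|F\|\le K$. Since $E_0\Omega F=E_0$, we have
$$E=YF+E_1(I-\Omega F).$$
Thus $\|(I-\Pi)E\|\le K^{O(1)}\varepsilon$.

Apply Lemma 2 to $H$ to get $Z$. Compute $U=YZ$ accurately enough that $\|UU^*-\Pi\|\le\varepsilon$, and compute $W=U^*E$. The stored matrices satisfy
$$\|U\|\le2,\qquad\|W\|\le K^{O(1)},\qquad\|X^2-(I+UW)\|\le K^{O(1)}\varepsilon.$$

*Step 2: reduction to order $k$.* Call a square matrix $S$ *regular* if both $\|S\|$ and $\sup_{t\in\mathbb R}(1+t^2)\|(S+t^2)^{-1}\|$ are at most $K^{O(1)}$. For large $a$, a perturbation of size $K^{O(1)}\varepsilon$ preserves regularity, by a Neumann series. Such a perturbation changes
$$S^{-1/2}=\frac2\pi\int_0^\infty(S+t^2)^{-1}\,dt$$
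by at most $K^{O(1)}\varepsilon$, by the resolvent identity.

The matrix $X^2$ is regular, because (3) gives
$$|x^2+t^2|=|x+it|\,|x-it|\ge\max(\Gamma^{-2},\,t^2-\Gamma^2).$$
Hence $I+UW$ is regular, and $X(I+UW)^{-1/2}$ is within $K^{O(1)}\varepsilon$ of $\operatorname{sgn}X$. The $k\times k$ matrix $S=I+WU$ is also regular, since
$$(S+t^2)^{-1}=(1+t^2)^{-1}\big(I-W(I+UW+t^2)^{-1}U\big).$$

Use the scalar identity $(1+z)^{-1/2}=1-z/(1+z+\sqrt{1+z})$ and the rule $\varphi(UW)U=U\varphi(WU)$. They give
$$(I+UW)^{-1/2}=I-U(S+S^{1/2})^{-1}W.\tag{6}$$
Moreover,
$$(S+S^{1/2})^{-1}=\frac2\pi\int_0^\infty\frac{(S+t^2)^{-1}}{1+t^2}\,dt$$
has norm at most $K^{O(1)}$. It therefore suffices to compute $S^{1/2}$ to error $K^{O(1)}\varepsilon$.

*Step 3: the small problem.* We use the standard identity [13]
$$\Phi=\begin{pmatrix}0&S\\I&0\end{pmatrix},\qquad\operatorname{sgn}\Phi=\begin{pmatrix}0&S^{1/2}\\S^{-1/2}&0\end{pmatrix},$$
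which follows from $\Phi^2=\operatorname{diag}(S,S)$.

Let $\Gamma_1=K^{O(1)}$ be an upper bound for $\|\Phi\|$. Apply Fact A to $\Phi/\Gamma_1$ with $\gamma=\varepsilon/(4\Gamma_1)$, $t=K/\gamma$ and $r\to0$. This gives a random $\Phi'$ with $\|\Phi'-\Phi\|\le\varepsilon$ and $\kappa_V(\Phi')$ moderate. The failure probability is $O(1/K)$, because $k\ge b$.

The matrix $\Phi'^2$ is regular, and $\|\operatorname{sgn}\Phi'-\operatorname{sgn}\Phi\|\le K^{O(1)}\varepsilon$. Also,
$$(\Phi'-it)^{-1}=(\Phi'+it)(\Phi'^2+t^2)^{-1}$$
has norm at most $K^{O(1)}$ for all real $t$. So the eigenvalues of $\Phi'$ are at distance at least $K^{-O(1)}$ from the imaginary axis. Thus $\Phi'$ satisfies (3) with a moderate parameter, and Lemma 3 computes its sign accurately in $O(b\,T(k))$ operations. ∎

**Lemma 6 (projectors).** Given $c$ and $r$, in $O(T(m)\log^2b)$ operations we can accurately compute the spectral projector of $B$ for a disc $\Delta(c,r')$ with $r\le r'\le2r$.

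*Proof.* Let $r_j=r(1+j/(2b^2))$. For any even $j$ with $0\le j\le2b^2$, Lemma 4 supplies an integer $\nu_j$ with $\#(c,r_j)\le\nu_j\le\#(c,r_{j+1})$.

Start with the index interval $[0,2b^2]$. Repeatedly bisect it, keeping the half over which $\nu$ increases less. After $O(\log b)$ counts we have an even $j$ with $\nu_{j+2}-\nu_j\le m/b^2$. The annulus $r_{j+1}<|z-c|\le r_{j+2}$ then contains at most $m/b^2$ eigenvalues.

Draw $r'$ from the middle third of $[r_{j+1},r_{j+2}]$. Every eigenvalue outside the annulus gives $\big||\mu|-1\big|\ge1/(12b^2)$. So, for any prescribed $\varepsilon=K^{-a}$, some $N=O(b^3)$ in (5) brings the corresponding eigenvalues of $X_J$ within $\varepsilon/3$ of $\pm1$.

If $m<b^2$, the annulus is empty and $\|X_J-\operatorname{sgn}X_J\|\le K\varepsilon$. Otherwise apply Lemma 5 to $X_J$ with $k=\lfloor m/b\rfloor\ge b$. This costs $O(T(m))$, since $T(k)\le T(m)/b^2$. ∎

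## 5. Finding a balanced split

From now on, put
$$k=\lfloor m/9\rfloor,\qquad h=m-k.$$
Call a disc *heavy* if it contains at least $h$ eigenvalues of $B$. Let $\Delta(c_*,\rho)$ be a heavy disc of least radius. Since $h\ge2$, we have $\rho\ge1/(2K)$. Since $h>m/2$, any two heavy discs meet. Thus
$$\Delta(c,R)\text{ heavy}\quad\Longrightarrow\quad\rho\le R\ \text{ and }\ |c-c_*|\le R+\rho.\tag{7}$$

Our goal is a heavy disc of radius $O(\rho)$. The geometric tests below have constant-factor slack, and all radii at which we count are at least $K^{-2}$. Rounding of centres and distances is therefore harmless.

**Lemma 7 (probing).** Given $z$ and $R$, in $O(T(m)\log b)$ operations we can either return a heavy disc of radius $R/10$ or report "none". We return a disc whenever $|z-c_*|\le2R$ and $\rho\le R/40$.

*Proof.* Take an $R/50$-net of $\Delta(z,2R)$ of constant size. At each net point $y$, apply Lemma 4 with radius $R/20$ and $\theta=1$. If some count is at least $h$, return $\Delta(y,R/10)$, which is then heavy. Under the stated conditions, some $\Delta(y,R/20)$ contains $\Delta(c_*,\rho)$, so such a count occurs. ∎

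**Lemma 8 (searching a list).** Given $t>0$ and a list of $O(\min(m,b))$ points, in $O(T(m)\log^2b)$ operations we can either return a heavy disc of radius $4t$ or report "none". We return a disc whenever $\rho\le t$ and some listed point $z_*$ satisfies $|z_*-c_*|\le t$.

*Proof.* Find a smallest disc $\Delta(z,R_0)$ that is centred at a listed point and contains more than half of the list. Apply Lemma 7 to $z$ and $R=\max(R_0,40t)$. There are three cases.

1. *The probe returns a disc and $R=40t$.* Return that disc.

2. *The probe returns $\Delta(y,R/10)$ and $R=R_0>40t$.* Keep only the listed points in $\Delta(y,R/5)$. At most half remain, since otherwise a disc of radius $2R/5$ about one of them would contradict the minimality of $R_0$. Under the stated conditions $z_*$ remains, because (7) gives $|y-z_*|\le R/10+2t\le3R/20$.

3. *The probe reports "none".* Delete the points in $\Delta(z,R_0)$, which are more than half of the list. Under the stated conditions, Lemma 7 implies $|z-c_*|>2R$, so $z_*$ remains.

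Repeat, and report "none" if the list becomes empty. There are $O(\log b)$ rounds. Finding the discs $\Delta(z,R_0)$ by sorting distances costs $O(m^2\log b)$ in total. ∎

The next lemma produces the list.

**Lemma 9 (locating a cluster).** Let $\Delta(c,R)$ be heavy, and let $L$ be a power of two with $\max(2048,\log b)\le L\le b$. In $O(T(m)\log^2b)$ operations with $O(b)$ bits, we can produce a list of $O(\min(m,b))$ points with the following property. If $\rho\le2^{-L}R$, then some listed point is within $t=\frac14\,2^{-L/256}R$ of $c_*$.

*Proof.* The cost bounds below hold in all cases. For correctness, assume $\rho\le2^{-L}R$.

By Lemma 6, compute the projector $P$ for a disc about $c$ whose radius lies between $3R$ and $6R$. By (7), this disc contains $\Delta(c_*,\rho)$. Put
$$M=\frac{P(B-c)}{12R}=V\operatorname{diag}(\mu_i)V^{-1},\qquad\mu_*=\frac{c_*-c}{12R}.$$
All $|\mu_i|$ and $|\mu_*|$ are at most $1/2$. There is a set $\mathcal C$ of $h$ indices such that $\lambda_i\in\Delta(c_*,\rho)$, and hence $|\mu_i-\mu_*|\le2^{-L}$, for $i\in\mathcal C$.

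Set
$$d=32b/L,\qquad s=\lfloor k/d\rfloor+1,\qquad D=\min(2d,\,m+1),\qquad\tau=K^{-12}.$$
Then $sd>k$. If $s>1$, then $d\le k$, so $D=2d$ and
$$sD\le2(k+d)\le4k\le h/2.\tag{8}$$
In every case $sD\le m+1$.

Draw an $m\times s$ Gaussian matrix $\Omega$, and form the block Krylov matrix
$$\Psi=[\,\Omega,\ M\Omega,\ \dots,\ M^{D-1}\Omega\,].$$
We compute it in $O(\log b)$ multiplications by Keller-Gehrig's doubling method [14]: square $M$ repeatedly, and multiply the first $2^j$ blocks by $M^{2^j}$. In the eigenbasis, every power of $M$ has norm at most 1. Measured in that basis, each doubling amplifies previous errors by only a constant factor. So $\Psi$ is computed accurately.

Identify $u=(u_0,\dots,u_{D-1})\in(\mathbb C^s)^D$ with the vector polynomial $u(z)=\sum_ju_jz^j$. Let $w_i$ be the $i$th row of $V^{-1}\Omega$. Then
$$(V^{-1}\Psi u)_i=w_i\,u(\mu_i).\tag{9}$$
We have $\|u(\mu_i)\|\le2\|u\|$, and (1) gives $\|V^{-1}\Omega\|_F\le K^2$.

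**Claim 1.** *There is a unit vector $u$ with $\|\Psi u\|\le\tau$.*

If $D=m+1$, then $\Psi$ has more columns than rows, and the claim is immediate. Otherwise $D=2d$. Vector polynomials $v$ of degree less than $d$ form a space of dimension $sd>k$. So some nonzero $v$ satisfies the $k$ linear equations $w_iv(\mu_i)=0$ for $i\notin\mathcal C$. Take
$$u(z)=(z-\mu_*)^d\,v(z),$$
scaled so that $\|u\|=1$.

On $|z|=1$ we have $\|u(z)\|\le\sqrt D$, and hence $\|v(z)\|\le2^d\sqrt D$. By the maximum principle, the latter bound holds throughout the unit disc. For $i\in\mathcal C$, therefore,
$$\|u(\mu_i)\|\le2^{-Ld}\,2^d\sqrt D\le K^{-16}\sqrt D.$$
The other coordinates in (9) vanish. So $\|\Psi u\|\le K^{-14}\sqrt D\le\tau$, proving Claim 1.

**Claim 2.** *Except with probability $O(1/K)$, every $u$ with $\|u\|\le1$ and $\|\Psi u\|\le\tau$ satisfies $\|u(\mu_i)\|\le K^{-3}$ for some $i\in\mathcal C$.*

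By (9), such a $u$ has $|w_iu(\mu_i)|\le K\tau$ for all $i$.

The columns of $V^{-1}\Omega$ are independent Gaussian vectors with covariance $(V^*V)^{-1}\succeq I$. So $V^{-1}\Omega$ is distributed as a standard Gaussian matrix plus an independent matrix. Conditioning on the second summand shows that, for any fixed nonzero vectors $y_i\in\mathbb C^s$ and any $x>0$,
$$\Pr\big[\,|w_iy_i|\le x\text{ for all }i\in\mathcal C\,\big]\le\prod_{i\in\mathcal C}\frac{x^2}{\|y_i\|^2}.\tag{10}$$

If $s=1$, then (10) shows that some $i\in\mathcal C$ has $|w_i|\ge1/K$, except with probability at most $K^{-2h}$. For that $i$, we get $|u(\mu_i)|\le K^2\tau\le K^{-3}$.

If $s>1$, take a $\tau$-net of the unit ball of $\mathbb C^{sD}$. By (8), it can be chosen with at most $(3/\tau)^{2sD}\le(3/\tau)^h$ points. If some $u$ violates the claim, then a nearest net point $u'$ satisfies
$$\|u'(\mu_i)\|\ge\tfrac12K^{-3}\quad\text{and}\quad|w_iu'(\mu_i)|\le3K^2\tau\qquad\text{for all }i\in\mathcal C.$$
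For fixed $u'$, (10) bounds the probability of this by $(36K^{10}\tau^2)^h$. The union bound gives
$$(108K^{10}\tau)^h=(108/K^2)^h\le1/K,$$
proving Claim 2.

**Extracting a scalar polynomial.** Accurately compute
$$Y=\tau^2(\Psi^*\Psi+\tau^2I)^{-1}.$$
Then $\|Y\|\le1$ and $\|\Psi Y\|\le\tau/2$. Claim 1 gives $\|Y\|\ge1/2$, so some entry of $Y$ has modulus at least $1/(2m+2)$.

Take the computed column that contains the largest entry, and multiply it by $1/2$ to obtain $u$. Then $\|u\|\le1$ and $\|\Psi u\|\le\tau$, and that entry of $u$ has modulus at least $1/K$. Let $f$ be the coordinate of $u(z)$ that contains this entry.

Thus $\deg f<D$, all coefficients of $f$ have modulus at most 1, and one has modulus at least $1/K$. By Claim 2,
$$|f(\mu_i)|\le K^{-3}\quad\text{for some }i\in\mathcal C.$$
Fix this index $i$.

**Factoring it.** Let $\tilde f(z)=f(z)+K^{-3}z^{2D}$. Since $|f(z)|<|z|^D$ for $|z|\ge2$, all roots of $\tilde f$ have modulus at most $\zeta=2^{\lceil3b/D\rceil}$. The polynomial $\tilde f(\zeta z)$ has 1-norm at most $(D+1)2^{6b+2D}\le K^7$.

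Apply Fact B to $\tilde f(\zeta z)$ with $\beta=10b+2D\log(2D)$. We have $\beta=O(b)$, because $2D\le b$ and $D\le64b/\log b$. The cost is $O(m^2\log b)$ operations, because $D\le m+1$. Scaling back gives
$$q(z)=K^{-3}\prod_{j=1}^{2D}(z-z_j),\qquad\|q-\tilde f\|_1\le K^{-3}.$$

Consequently $|q(\mu_i)|\le3K^{-3}$. Also $q$ has a coefficient of modulus at least $1/(2K)$, so $\max_{|z|=1}|q(z)|\ge1/(2K)$.

Let $\eta=\min_j|\mu_i-z_j|$, and suppose $\eta>0$. For $|z|=1$ we have $|z-z_j|\le(1+2/\eta)|\mu_i-z_j|$. Multiplying over $j$ gives
$$(1+2/\eta)^{2D}\ge K^2/6\ge2^b.$$
Since $2D\le128b/L$, we obtain $\eta\le4\cdot2^{-L/128}$. This bound also holds if $\eta=0$.

Output the points $c+12Rz_j$ for which $|z_j|\le1$. One of them is within
$$\rho+12R\eta\le49\cdot2^{-L/128}R\le t$$
of $c_*$. The last inequality uses $L\ge2048$. ∎

**Proposition 10.** There is an absolute constant $\alpha>0$ such that, in $O(T(m)\log^3b)$ operations, we can accurately compute a spectral projector of $B$ whose rank lies in $[\alpha m,(1-\alpha)m]$.

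*Proof.* We maintain a heavy disc $\Delta(c,R)$ and a power of two $L$ with
$$R\le2^{2L}\rho.$$
Initially we take $\Delta(0,3)$ and $L=b$.

While $L\ge\max(2048,\log b)$, apply Lemma 9 and then Lemma 8, with the same $t$.

* If a disc is returned, it is heavy and has radius $2^{-L/256}R$. Make it the current disc.
* If "none" is reported, the two lemmas imply $\rho>2^{-L}R$. Halve $L$, which preserves the invariant.

Since $R\ge\rho$ always, the first case occurs at most 512 times for each value of $L$. So there are $O(\log b)$ rounds, each costing $O(T(m)\log^2b)$.

At the end of this loop, $\log(R/\rho)=O(\log b)$. Now apply Lemma 7 to the current $c$ and $R$, replacing the disc each time, until it reports "none". This takes $O(\log b)$ probes. Since $|c-c_*|\le2R$ by (7), the final disc satisfies $\rho>R/40$.

Cover the final disc by a constant number $N_0$ of discs $\Delta(y,r)$ with $r=R/160$. Apply Lemma 4 to each with $\theta=1$, and choose the $y$ with the largest count. Then $\#(y,2r)\ge h/N_0$. On the other hand $4r<\rho$, so $\#(y,4r)\le h-1<8m/9$.

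Lemma 6, applied with centre $y$ and radius $2r$, gives the required projector. ∎

## 6. Proof of Theorem 1

We need a standard perturbation estimate.

**Lemma 11.** Let $B=V\Lambda V^{-1}$ have order $m$, with $\Lambda$ diagonal, $\kappa(V)\le\Gamma$ and $\operatorname{gap}(B)\ge1/\Gamma$. If $\|E\|\le1/(8m\Gamma^2)$, then $B+E$ has an eigenvector matrix $V(I+Y)$ with $\|Y\|\le4m\Gamma^2\|E\|$. Corresponding eigenvalues differ by at most $\Gamma\|E\|$.

*Proof.* Put $E'=V^{-1}EV$, so that $\|E'\|\le\Gamma\|E\|$. On the circle of radius $1/(2\Gamma)$ about $\lambda_i$, the resolvents of $\Lambda$ and $\Lambda+E'$ have norms at most $2\Gamma$ and $4\Gamma$, respectively.

By the resolvent identity, the spectral projector $P_i$ of $\Lambda+E'$ for this circle satisfies $\|P_i-e_ie_i^*\|\le4\Gamma^2\|E\|<1$. So $P_i$ has rank one. Take $P_ie_i$ as the $i$th column of $I+Y$. The eigenvalue bound is the Bauer–Fike theorem. ∎

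**Regularization.** Apply Fact A with $\gamma=\delta/5$, $t=30n^2/\delta$ and $r=2/K$. For large $C_0$, its three failure terms are at most $1/(10n)$, $1/(4n)$ and $1/(10n)$. With probability at least $1-1/(2n)$, the matrix $A'=A+\gamma G$ therefore satisfies
$$\|A'-A\|\le\tfrac45\delta,\qquad\kappa_V(A')<30n^2/\delta\le K/2,\qquad\operatorname{gap}(A')>2/K.$$

Fix $\varepsilon=K^{-a}$ for a large constant $a$. The same $\varepsilon$ is used throughout the recursion. Below, exponents written as $K^{O(1)}$ are independent of $a$. Store $A'$ to error $\varepsilon$.

**Recursion.** For a matrix of order 1, return its entry and the eigenvector 1. For a tame $B$ of order $m\ge2$, use Proposition 10 to compute a projector $P_1$, and put $P_2=I-P_1$. Their ranks $m_1,m_2$ are obtained by rounding their traces.

For $j=1,2$, draw an $m\times m_j$ Gaussian matrix $\Omega_j$ and let $Y_j=P_j\Omega_j$. The nonzero singular values of $P_j$ lie in $[1,K]$. By (1) and unitary invariance, all singular values of $Y_j$ lie in $[1/K,K^2]$.

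Apply Lemma 2 to $Y_j^*Y_j$ to get $Z_j$. The product $Y_jZ_j$ accurately approximates its polar factor $Q_j$, which is an isometry onto the range of $P_j$. Store $\hat Q_j$ and $B_j$ with
$$\|\hat Q_j-Q_j\|\le\varepsilon,\qquad\|B_j-Q_j^*BQ_j\|\le\varepsilon.$$
Recurse on $B_1$ and $B_2$. Return their computed eigenvalues, and their computed eigenvectors multiplied by $\hat Q_1$ and $\hat Q_2$, respectively.

**Every subproblem is tame.** The matrix $Q_j^*BQ_j$ is the restriction of $B$ to an invariant subspace. Its norm is no larger than that of $B$, and its gap is no smaller. If $V_j$ is the relevant set of columns of an eigenvector matrix $V$ of $B$, then $Q_j^*V_j$ is an eigenvector matrix of the restriction. It has the same singular values as $V_j$, so its condition number is at most $\kappa(V)$.

By Lemma 11, passing to $B_j$ worsens the norm, the gap and $\kappa_V$ by at most an additive $K^{O(1)}\varepsilon$. The recursion has depth less than $n$. So, for large $a$, all subproblems remain tame.

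**Accuracy.** By Lemma 11, the eigenvalues and suitably phased unit eigenvectors of $B_j$ are within $K^{O(1)}\varepsilon$ of those of $Q_j^*BQ_j$. The isometry $Q_j$ maps the latter to unit eigenvectors of $B$, and it does not amplify errors. Each level therefore adds at most $K^{O(1)}\varepsilon$ to the error of each eigenpair.

It follows that the output $(\hat V,\hat\Lambda)$ is within $K^{O(1)}\varepsilon$ of an exact diagonalization $(V_0,\Lambda_0)$ of $A'$ in which $V_0$ has unit columns.

Normalizing the columns of any eigenvector matrix $W$ gives a matrix of norm at most $\sqrt n$, whose inverse has norm at most $\kappa(W)$. Hence $\kappa(V_0)\le30n^{2.5}/\delta$. For large $a$, we conclude that
$$\kappa(\hat V)\le32n^{2.5}/\delta,\qquad\|A'-\hat V\hat\Lambda\hat V^{-1}\|\le K^{O(1)}\varepsilon\le\delta/10.$$
Together with $\|A'-A\|\le4\delta/5$, this proves the diagonalization guarantee.

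**Schur form.** Apply Lemma 2 to $\hat V^*\hat V$ to get an upper triangular $Z$. Put $Q=\hat VZ$ and $R=Z^{-1}\hat\Lambda Z$. Then $R$ is upper triangular, $\|Q^*Q-I\|\le\varepsilon$, and $QRQ^{-1}=\hat V\hat\Lambda\hat V^{-1}$. Computing $Q$ and the upper triangle of $R$ accurately gives the Schur guarantee.

**Cost and probability.** A node of order $m$ costs $O(T(m)\log^3b)$ operations. Since $T(m)/m^2$ is nondecreasing,
$$T(m_1)+T(m_2)\le\frac{m_1^2+m_2^2}{m^2}\,T(m)\le(1-\alpha)T(m).$$
The total cost is therefore $O(T(n)\log^3b)$. All nodes use the same accuracy requirements, so a single precision $p=O(b)$ suffices.

Each node makes $O(\log^2b)$ random steps. The probability that any step fails is $O(n\log^2b/K)\le1/(2n)$. The overall failure probability is thus at most $1/n$. We abort any execution that exceeds the operation budget.

**Bit complexity.** An operation on $O(b)$-bit numbers costs $O(b\log b)$ bit operations [12]. The algorithm draws $O(n^2\log b)$ Gaussians in total. Each can be generated from random bits in $O(b\log^2b)$ bit operations, using the Box–Muller formula and fast evaluation of elementary functions [7]. The total is $O(T(n)\,b\log^4b)$. Since $b=\Theta(\log(n/\delta))$, Theorem 1 follows. ∎

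## 7. Matrix multiplication reduces to diagonalization

**Proposition 12.** The product of two $n\times n$ integer matrices with $\beta$-bit entries can be recovered from one diagonalization of order $3n$ with $\log(1/\delta)=O(\beta+\log n)$. The reduction uses $O(n^2)$ further operations on numbers of $O(\beta+\log n)$ bits.

*Proof.* Let the matrices be $F$ and $G$. Let $\Lambda_1,\Lambda_2,\Lambda_3$ be the three consecutive $n\times n$ diagonal blocks of $\operatorname{diag}(1,\dots,3n)/(6n)$. For a large constant $C$, put $\theta=2^{-\beta}(2n)^{-C}$ and
$$A=\begin{pmatrix}\Lambda_1&\theta F&0\\0&\Lambda_2&\theta(G\Lambda_3-\Lambda_2G)\\0&0&\Lambda_3\end{pmatrix}.$$
Then $\|A\|\le1$ and $\operatorname{gap}(A)=1/(6n)$. Lemma 11 gives $\kappa_V(A)\le2$.

The eigenvectors belonging to $\Lambda_3$ are the columns of
$$\begin{pmatrix}H\\\theta G\\I\end{pmatrix},\qquad\text{where}\quad H\Lambda_3-\Lambda_1H=\theta^2FG.$$

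Take any diagonalization of $A$ with backward error $\delta=\theta^2(2n)^{-C}$. Select these $n$ eigenvectors by their eigenvalues, and rescale each so that its entry on the diagonal of the bottom block is 1. By Lemma 11, this determines $H$ to error $(2n)^{O(1)}\delta$.

Each entry of $FG$ is a known multiple of the corresponding entry of $H$, with multiplier at most $\theta^{-2}$. For large $C$, rounding recovers $FG$ exactly. ∎
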